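# The Round Complexity of Approximate Submodular Function Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a submodular function $f:2^{[n]}\to[-1,1]$ can be minimized to additive error $\varepsilon$ in $O(\varepsilon^{-1}\log n)$ rounds of evaluation queries, using $O(n\varepsilon^{-2}\log^3 n)$ queries in total. The best previous parallel algorithm used $\tilde O(n^{1/3}\varepsilon^{-2/3})$ rounds and $\tilde O(n^2\varepsilon^{-2})$ queries. We also prove that $\Omega\big(\varepsilon^{-1}\log n/\log(\varepsilon^{-1}\log n)\big)$ rounds are necessary for $n^{-1/40}\le\varepsilon\le 1/36$, even with $2^{\sqrt n}$ queries. Chakrabarty, Chen and Khanna asked whether the number of rounds must be polynomial in $n$ or can be independent of $n$. The answer is neither: the dependence is logarithmic, up to a factor $\log\log n$.

## 1. Introduction

Let $n\ge2$, and let $f:2^{[n]}\to[-1,1]$ be submodular with $f(\emptyset)=0$. An *$\varepsilon$-minimizer* is a set $S$ with $f(S)\le\min f+\varepsilon$. An algorithm accesses $f$ in *rounds*. In each round it submits a batch of sets, which may depend on earlier answers, and receives their values. We count rounds and queries, and allow exact real arithmetic.

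### Previous results

Chakrabarty, Jain and Kothari [CJK14] gave a pseudopolynomial bound for the Fujishige–Wolfe algorithm for submodular function minimization (SFM). Later first-order methods reduced the number of queries for an $\varepsilon$-minimizer to $\tilde O(n^{5/3}\varepsilon^{-2})$ [CLSW17] and then to $\tilde O(n\varepsilon^{-2})$ [ALS20]. Exact SFM can be solved with $O(n^2\log n)$ queries [J22], now also in polynomial time [EN26]. The known round bounds for these algorithms are at least linear in $n$.

To our knowledge, the only sublinear round bound for general bounded functions is due to Chakrabarty, Graur, Jiang and Sidford [CGJS23].

| Algorithm | Rounds | Queries |
|---|---|---|
| [J22] (exact) | $O(n\log n)$ | $O(n^2\log n)$ |
| [ALS20] | $\tilde O(n\varepsilon^{-2})$ | $\tilde O(n\varepsilon^{-2})$ |
| [CGJS23] | $\tilde O(n^{1/3}\varepsilon^{-2/3})$ | $\tilde O(n^2\varepsilon^{-2})$ |
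| **This paper** | $O(\varepsilon^{-1}\log n)$ | $O(n\varepsilon^{-2}\log^3n)$ |

The algorithm of [CGJS23] treats the Lovász extension as an arbitrary $\ell_\infty$-Lipschitz convex function. For that class, $\tilde\Omega(n^{1/3})$ rounds are necessary even for constant $\varepsilon$ [N94]. Better bounds were known under additional assumptions: two rounds and $n^{O(M)}$ queries for integer values in $[-M,M]$ [CGJS23], and $\tilde O(\mathrm{poly}(k))$ rounds when some minimizer has at most $k$ elements [GJS23].

Lower bounds on the rounds for exact SFM were proved in [BS20, CCK21, CGJS22]. For $\varepsilon$-minimizers, Chakrabarty, Chen and Khanna [CCK21] gave a lower bound of $\tilde\Omega(1/\varepsilon)$ rounds. Writing $N$ for the size of the ground set, they asked

> "whether a $\mathrm{poly}(N,\frac1\varepsilon)$-lower bound can be shown on the number of rounds, or whether one can achieve efficient $\varepsilon$-approximations in rounds independent of $N$."

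### New results

**Theorem 1.** For every $\varepsilon\in(0,1)$ there is a randomized algorithm that returns a set $S$ with $\mathbb E f(S)\le\min f+\varepsilon$. It uses $O(\varepsilon^{-1}\log n)$ rounds and $O(n\varepsilon^{-2}\log^3n)$ queries.

Run $O(\log(1/\eta))$ copies in parallel with error $\varepsilon/2$ and keep the best output. By Markov's inequality, this gives an $\varepsilon$-minimizer with probability $1-\eta$. Rescaling and taking $\varepsilon=1/(2M)$ gives the following.

**Corollary 2.** An integer-valued submodular function with values in $[-M,M]$ can be minimized exactly, with high probability, in $O(M\log n)$ rounds and $\tilde O(nM^2)$ queries.

Up to logarithms, this improves the $\tilde O(n^{1/3}M^{2/3})$ rounds of [CGJS23] by a factor $(n/M)^{1/3}$. The improvement therefore covers the whole range in which that bound is sublinear. The number of queries drops by a factor of about $n$ and matches the sequential bound of [ALS20].

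**Theorem 3.** There is a constant $c>0$ such that the following holds for all sufficiently large $n$ and all $\varepsilon\in[n^{-1/40},1/36]$. Suppose a randomized algorithm makes at most $2^{\sqrt n}$ queries and, for every $f$, returns an $\varepsilon$-minimizer with probability at least $1/2$. Then its worst-case number of rounds is at least
$$\frac{c\,\ln n}{\varepsilon\,\ln(\varepsilon^{-1}\ln n)}.$$

The two theorems differ by a factor $O(\log(1/\varepsilon)+\log\log n)$, which we do not remove. The functions in Theorem 3 do not have a small integer range, so we make no claim that the dependence on $M$ in Corollary 2 is optimal.

### Ideas and their sources

Our algorithm resembles the scheme of [CJK14]: use greedy vectors to solve a regularized problem on the base polytope at rate $1/t$, then round an approximate solution through its level sets. Their regularizer is the Euclidean norm, which costs a polynomial factor in $n$. We use a regularizer determined by $f$ itself and work with its convex conjugate, a randomly perturbed Lovász extension.

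Random smoothing was used for parallel optimization in [DBW12, CGJS23], and its interpretation as regularization appears in [ALST14]. Our main observation is that submodularity makes the Hessian of the smoothed function a graph Laplacian. This Hessian is dominated by a diagonal matrix of *constant trace*. Moreover, the diagonal can be taken to be a gradient with respect to the coordinatewise noise levels.

This allows an accelerated method in the spirit of Sherman's area convexity [S17, JT23], with an optimistic step as in [RS13]. The results of [S17, JT23] concern explicit box–simplex games. Applied to the up to $n!$ vertices of a base polytope, they would give $\tilde O(n/\varepsilon)$ iterations.

The lower bound uses a hidden random partition, as in [BS20, CCK21]. It also draws on hiding sets by truncation [SF11], symmetrizing near the diagonal [V13, LLV20], and geometrically separated scales [BS18].

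## 2. Preliminaries

Products, squares and absolute values of vectors are taken coordinatewise. For a positive vector $h$, write $\|v\|_h^2=\sum_ih_iv_i^2$ and $\|v\|_{1/h}^2=\sum_iv_i^2/h_i$. Write $y(S)=\sum_{i\in S}y_i$. The base polytope is
$$B=\{y\in\mathbb R^n: y(S)\le f(S)\text{ for all }S,\ \ y([n])=f([n])\}.$$
For $z\in\mathbb R^n$, the *greedy vector* $g(z)$ is defined by
$$g_i(z)=f(S_i\cup\{i\})-f(S_i),\qquad S_i=\{j: z_j>z_i,\text{ or } z_j=z_i\text{ and }j<i\}.$$
Each coordinate costs two queries. The Lovász extension is $\hat f(z)=\max_{y\in B}\langle y,z\rangle$. It is convex and positively homogeneous. We use four facts.

* **(G1)** $g(z)\in B$ and $\hat f(z)=\langle g(z),z\rangle$. Hence $g(z)$ is a subgradient of $\hat f$ at $z$.
* **(G2)** For $x\in[0,1]^n$, $\hat f(x)=\int_0^1f(\{i:x_i>\tau\})\,d\tau$. Hence one round of at most $n+1$ queries finds $S$ with $f(S)\le\hat f(x)$.
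* **(G3)** $g_i(z)$ is nondecreasing in $z_i$ and nonincreasing in $z_j$ for $j\ne i$. Also $g(z+c\mathbf 1)=g(z)$ for all $c\in\mathbb R$.
* **(G4)** $\|y\|_1\le3$ for all $y\in B$.

Facts (G1) and (G2) are classical [E70, L83], and (G3) follows directly from diminishing returns. For (G4), let $P=\{i:y_i>0\}$. Then $\|y\|_1=2y(P)-f([n])\le3$.

## 3. The perturbed Lovász extension

Let $u$ be uniform on $(-1,1)^n$. For $\theta\in\mathbb R^n$ and $s\in[0,1]^n$, define
$$Z_i(u)=\theta_i+s_iu_i+\ln\frac{1+u_i}{1-u_i},\qquad \Phi(\theta,s)=\mathbb E\hat f(Z)+\frac1n\sum_is_i .$$
The *gradient pair* $(y,h)$ at $(\theta,s)$ is
$$y=\mathbb E\,g(Z)\in B,\qquad h_i=\frac1n+\mathbb E[u_i\,g_i(Z)].$$
Since $Z_i$ is increasing in $u_i$, (G3) gives $h_i\ge1/n$.

**Lemma 4.** Let $(y,h)$ be the gradient pair at $(\theta,s)$.

(a) $\Phi(\theta,s)\ge\hat f(\theta)$, and $\Phi(0,s)\le3\ln(2n)+7$.

(b) Let $p,q\in\mathbb R^n$ with $s+q\in[0,1]^n$. Put $\rho=|p|+|q|$ and
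$$D=\Phi(\theta+p,s+q)-\Phi(\theta,s)-\langle y,p\rangle-\langle h,q\rangle.$$
Then $D\ge0$. If $\|\rho\|_\infty\le1/3$, then $D\le2\|\rho\|_h^2$.

(c) $\mathbb E|g_i(Z)-y_i|\le6h_i$ for every $i$.

*Proof.* The first claim in (a) is Jensen's inequality. For the second, $\xi_i=\ln\frac{1+u_i}{1-u_i}$ satisfies $\Pr[|\xi_i|>t]\le2e^{-t}$, so $\mathbb E\|\xi\|_\infty\le\ln(2n)+1$. Now use $\hat f(z)\le3\|z\|_\infty$.

The inequality $D\ge0$ is the expectation of the subgradient inequality $\hat f(Z+p+qu)\ge\hat f(Z)+\langle g(Z),p+qu\rangle$.

*Reduction to a smooth function.* Let $F(z)=\mathbb E\hat f(z+\sigma\zeta)$, where $\zeta$ is a standard Gaussian vector and $\sigma>0$. Then $F$ is smooth, its derivatives of every positive order are bounded, and $\nabla F(z)=\mathbb E g(z+\sigma\zeta)$.

As $\sigma\to0$, we have $F\to\hat f$ uniformly. Also $\nabla F(z)\to g(z)$ whenever $z$ has distinct coordinates, which holds for $Z$ almost surely. By bounded convergence, it suffices to prove the remaining claims with $(F,\nabla F)$ in place of $(\hat f,g)$ in all definitions. Then $\Phi$ is smooth and $\nabla\Phi=(y,h)$.

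Write $F_i$ and $F_{ij}$ for partial derivatives. By (G3), $F_{ij}\le0$ for $i\ne j$, and $\sum_jF_{ij}=0$. Consequently
$$\sum_j|F_{ij}|=2F_{ii},\qquad 0\le v^\top\nabla^2F\,v=\sum_{i<j}|F_{ij}|(v_i-v_j)^2\le2\sum_iF_{ii}v_i^2. \tag{1}$$
We have $dZ_j/du_j=s_j+2/(1-u_j^2)$. Integrate by parts in $u_j$, using the antiderivative $-(1-u_j^2)/2$ of $u_j$. The boundary terms vanish because $F_i$ is bounded, so
$$\mathbb E[u_jF_i(Z)]=\mathbb E\Big[F_{ij}(Z)\Big(1+\tfrac12s_j(1-u_j^2)\Big)\Big]. \tag{2}$$
The factor in parentheses lies in $[1,3/2]$. In particular,
$$\mathbb EF_{ii}(Z)\le h_i. \tag{3}$$

*The upper bound in (b).* By (1) and (3), at every point of the domain and in every direction $(p',q')$,
$$0\le\nabla^2\Phi[(p',q'),(p',q')]=\mathbb E\big[(p'+q'u)^\top\nabla^2F(Z)(p'+q'u)\big]\le2\,\big\||p'|+|q'|\big\|_h^2, \tag{4}$$
where $h$ is evaluated at that point.

For $\tau\in[0,1]$, let $\varphi(\tau)=\Phi(\theta+\tau p,s+\tau q)$. Let $h(\tau)$ be the value of $h$ at this point, and put $Q(\tau)=\langle h(\tau),\rho^2\rangle$. By (4), $\varphi''\le2Q$. By Cauchy–Schwarz for the form $\nabla^2\Phi$, and (4) again,
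$$Q'=\nabla^2\Phi[(p,q),(0,\rho^2)]\le\sqrt{2Q\cdot2\langle h(\tau),\rho^4\rangle}\le2\|\rho\|_\infty Q\le\tfrac23Q .$$
Hence $Q(\tau)\le e^{2/3}Q(0)\le2Q(0)$. It follows that $D=\int_0^1(1-\tau)\varphi''(\tau)\,d\tau\le2Q(0)$.

*Proof of (c).* Let $t,t'$ be independent and uniform on $(-1,1)$. For a bounded monotone function $\chi$,
$$\mathbb E|\chi(t)-\chi(t')|=\big|\mathbb E[(\chi(t)-\chi(t'))\operatorname{sign}(t-t')]\big|=2\,|\mathbb E[t\chi(t)]|,$$
because $\mathbb E[\operatorname{sign}(t-t')\mid t]=t$.

The function $F_i(Z(u))$ is monotone in each $u_j$, in a direction that does not depend on the other coordinates. Replace $u$ by an independent copy one coordinate at a time. Jensen's inequality and the triangle inequality, followed by (2), (1) and (3), give
$$\mathbb E|F_i(Z)-y_i|\le2\sum_j|\mathbb E[u_jF_i(Z)]|\le3\sum_j\mathbb E|F_{ij}(Z)|=6\,\mathbb EF_{ii}(Z)\le6h_i.\qquad\square$$

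## 4. Estimating a gradient pair in one round

**Lemma 5.** Let $k=\lceil2\ln n\rceil$ and $\nu=216k+63$. Given $(\theta,s)$ and an integer $N\ge1$, one round of $O(Nn\log n)$ queries produces unbiased estimates $(\tilde y,\tilde h)$ of the gradient pair $(y,h)$. They satisfy $\tilde h_i\ge1/n$ for all $i$, and
$$\mathbb E\|\tilde y-y\|_{1/h}^2\le\frac\nu N,\qquad\mathbb E\|\tilde h-h\|_{1/h}^2\le\frac\nu N.$$

*Proof.* It suffices to treat $N=1$ and average independent copies.

*The estimator.* Let $L=\lceil\log_2n\rceil$. Partition $[0,1)$ into the intervals
$$I_a=[1-2^{1-a},\,1-2^{-a})\quad(1\le a\le L),\qquad I_{L+1}=[1-2^{-L},1).$$
For each $a$, draw $\tau_a$ uniformly from $I_a$ and $u^a$ uniformly from $(-1,1)^n$, all independently. Let $g_i^a(\tau)$ be $g_i(Z(\cdot))$ evaluated at $u^a$ with its $i$-th coordinate replaced by $\tau$. Set
$$\tilde y_i=\sum_a|I_a|\,\frac{g_i^a(\tau_a)+g_i^a(-\tau_a)}2,\qquad \tilde h_i=\frac1n+\sum_a|I_a|\,\tau_a\,\frac{g_i^a(\tau_a)-g_i^a(-\tau_a)}2 .$$
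These estimates are unbiased and use $4n(L+1)$ nonadaptive queries. By (G3), $\tilde h_i\ge1/n$.

Let $G_i(u)=g_i(Z(u))-y_i$, and write $G_i(\tau,u)$ when $u_i$ is replaced by $\tau$. Let $\omega(\tau)$ be the length of the interval $I_a$ containing $|\tau|$. Subtracting $y_i$ from every $g_i^a$ changes neither variance. Bounding the variance of each independent summand by its second moment gives
$$\operatorname{Var}\tilde y_i,\ \operatorname{Var}\tilde h_i\ \le\ \sum_a|I_a|^2\,\mathbb E\,\frac{G_i(\tau_a,u)^2+G_i(-\tau_a,u)^2}2=\mathbb E[\omega(u_i)G_i(u)^2]. \tag{5}$$

*A moment bound.* For every $u$ we have $\sum_iG_i(u)=0$ and $\sum_i|G_i(u)|\le6$. The positive and negative parts therefore satisfy $\sum_iG_i^\pm(u)\le3$. In particular, $|G_i|\le3$.

Let $v\in(-1,1)^n$ have independent coordinates with $\Pr[v_j\le\tau]=\big(\frac{1+\tau}2\big)^{1/k}$. The coordinatewise maximum of $k$ independent copies $v^1,\dots,v^k$ is distributed as $u$. Since $G_i^+(\tau,\cdot)$ is nonnegative and nonincreasing,
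$$G_i^+(\tau,\max_lv^l)^k\le\prod_{l=1}^kG_i^+(\tau,v^l).$$
Taking expectations gives $\|G_i^+(\tau,u)\|_{L^k}\le\mathbb E\,G_i^+(\tau,v)$.

The right side is nondecreasing in $\tau$. Also $\Pr[v_i>\tau]\ge\frac{1-\tau}{2k}$ by Bernoulli's inequality. Hence
$$\|G_i^+(\tau,u)\|_{L^k}\le\frac{2k}{1-\tau}\,\mathbb E\,G_i^+(v).$$
The same argument, with the minimum of $k$ copies of $-v$, gives
$$\|G_i^-(\tau,u)\|_{L^k}\le\frac{2k}{1+\tau}\,\mathbb E\,G_i^-(-v).$$
Put $A_i=\mathbb EG_i^+(v)+\mathbb EG_i^-(-v)$. Then
$$\|G_i(\tau,u)\|_{L^k}\le\frac{2kA_i}{1-|\tau|},\qquad\sum_iA_i\le6. \tag{6}$$

*Conclusion.* For each $\tau$, either $\omega(\tau)\le1-|\tau|$ or $\omega(\tau)\le1/n$. By (6),
$$\|\omega(u_i)G_i(u)\|_{L^k}\le b_i:=2kA_i+3/n.$$
By Markov's inequality, $\omega(u_i)|G_i(u)|>3b_i$ has probability at most $3^{-k}\le n^{-2}$. Using Lemma 4(c) and $h_i\ge1/n$,
$$\mathbb E[\omega(u_i)G_i(u)^2]\le3b_i\,\mathbb E|G_i(u)|+9n^{-2}\le(18b_i+9/n)\,h_i.$$
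Divide by $h_i$ and sum over $i$. Since $\sum_ib_i\le12k+3$, the total is at most $\nu$. Now apply (5). $\square$

## 5. The algorithm and the proof of Theorem 1

Let $\beta=1/200$, and for $x\in[0,1]^n$ let $s(x)=2\beta(\mathbf 1-x^2)$.

**Algorithm** (with parameters $T$ and $N$). Start with $x_0=X_0=Y_0=0\in\mathbb R^n$. For $t=1,\dots,T$:

1. Use Lemma 5, with fresh randomness, to obtain estimates $(\tilde y_t,\tilde h_t)$ of the gradient pair $(y_t,h_t)$ at the point $\big(\beta(X_{t-1}+x_{t-1}),\ s(x_{t-1})\big)$.
2. Set $Y_t=Y_{t-1}+\tilde y_t$.
3. Let $x_t$ be the vector $-Y_t/(4\tilde h_t)$ with each coordinate clipped to $[0,1]$.
4. Set $X_t=X_{t-1}+x_t$.

Return the best level set of $X_T/T$, as in (G2).

The algorithm uses $T+1$ rounds. Step 3 minimizes $\langle Y_t,x\rangle+2\langle\tilde h_t,x^2\rangle$ over the cube, so
$$\langle Y_t+4\tilde h_tx_t,\ x-x_t\rangle\ge0\qquad\text{for all }x\in[0,1]^n. \tag{7}$$
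We analyze it through the potential
$$\Psi_t=\max_{x\in[0,1]^n}W_t(x),\qquad W_t(x)=-\beta\langle Y_t,x\rangle+\Phi\big(\beta X_t,\ s(x)+\beta(x-x_t)^2\big).$$
The second argument of $\Phi$ lies in $[0,3\beta]^n\subseteq[0,1]^n$. The next lemma shows that, with exact gradients, the potential never increases.

**Lemma 6.** Fix $t\ge1$. Write $y=y_t$, $h=h_t$, $e=\tilde y_t-y$ and $e'=\tilde h_t-h$. Then
$$\Psi_t-\Psi_{t-1}\le\beta\Big(-\langle e,x_{t-1}\rangle+\tfrac12\|e\|_{1/h}^2+8\|e'\|_{1/h}^2\Big).$$

*Proof.* Let $\ell$ be the affine function with gradient $(y,h)$ that agrees with $\Phi$ at the point used in Step 1. By Lemma 4(b), $\ell\le\Phi$. Put
$$v=x_t-x_{t-1},\qquad a=-\beta\langle Y_t,x_t\rangle+\ell(\beta X_t,s(x_t)).$$

*Lower bound on $\Psi_{t-1}$.* Evaluate $W_{t-1}$ at $x_t$ and use $\ell\le\Phi$:
$$\begin{aligned}\Psi_{t-1}&\ge-\beta\langle Y_t-\tilde y_t,x_t\rangle+\ell\big(\beta X_t-\beta x_t,\ s(x_t)+\beta v^2\big)\\&=a+\beta\langle e,x_t\rangle+\beta\|v\|_h^2.\end{aligned} \tag{8}$$

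*Upper bound on $\Psi_t$.* Fix $x\in[0,1]^n$ and put $w=x-x_t$. The argument of $\Phi$ in $W_t(x)$ differs from the point in Step 1 by
$$p=\beta v,\qquad q=s(x)-s(x_{t-1})+\beta w^2 .$$
Coordinatewise, $|q|\le4\beta|v+w|+\beta|w|$. Hence $\rho=|p|+|q|\le5\beta(|v|+|w|)$, and $\|\rho\|_\infty\le10\beta<1/3$. By Lemma 4(b), the difference $D=\Phi-\ell$ at this argument satisfies
$$D\le100\beta^2\big(\|v\|_h^2+\|w\|_h^2\big)=\tfrac\beta2\big(\|v\|_h^2+\|w\|_h^2\big).$$
Now use the identity $s(x)+\beta w^2-s(x_t)=-4\beta x_tw-\beta w^2$, and then (7):
$$\begin{aligned}W_t(x)&=a-\beta\langle Y_t+4hx_t,w\rangle-\beta\|w\|_h^2+D\\&\le a+4\beta\langle e'x_t,w\rangle-\tfrac\beta2\|w\|_h^2+\tfrac\beta2\|v\|_h^2 .\end{aligned}$$
Subtract (8) and write $x_t=x_{t-1}+v$:
$$\frac{W_t(x)-\Psi_{t-1}}\beta\le-\langle e,x_{t-1}\rangle+\Big(-\langle e,v\rangle-\tfrac12\|v\|_h^2\Big)+\Big(4\langle e'x_t,w\rangle-\tfrac12\|w\|_h^2\Big).$$
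By completing squares, the two brackets are at most $\frac12\|e\|_{1/h}^2$ and $8\|e'\|_{1/h}^2$ respectively. Maximizing over $x$ proves the lemma. $\square$

*Proof of Theorem 1.* Conditioned on the first $t-1$ iterations, $x_{t-1}$, $y_t$ and $h_t$ are fixed and $\mathbb Ee=0$. Lemmas 4(a), 5 and 6 therefore give
$$\mathbb E\Psi_T\le3\ln(2n)+7+9\beta T\nu/N.$$
Let $S^*$ minimize $f$. Evaluating $W_T$ at the indicator of $S^*$ and using Lemma 4(a),
$$\Psi_T\ge-\beta\,Y_T(S^*)+\beta T\,\hat f(X_T/T).$$
Since every $y_t$ lies in $B$, we have $\mathbb E\,Y_T(S^*)=\sum_t\mathbb E\,y_t(S^*)\le Tf(S^*)$. By (G2), the output $S$ satisfies
$$\mathbb Ef(S)-f(S^*)\le\frac{200\,(3\ln(2n)+7)}T+\frac{9\nu}N .$$
Suitable $T,N=O(\varepsilon^{-1}\log n)$ make the right side at most $\varepsilon$. The number of queries is $O(TNn\log n)=O(n\varepsilon^{-2}\log^3n)$. $\square$

## 6. The lower bound

Notation in this section is independent of Sections 3–5.

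The ground set is split into $K$ hidden parts. Part $i$ is linked to parts $i+2,i+4,\dots,i+2r$, with geometrically decreasing weights. A near-minimizer must treat the odd and even parts differently, all the way to the end of the sequence. However, each round reveals only two more parts. The range of the function is $O(K)$ and the optimality gap is $\Omega(r)$, so we can take $K\approx r/\varepsilon$.

### 6.1 Parameters

Set
$$\Lambda=\frac{\ln n}\varepsilon,\qquad r=\Big\lfloor\frac{\ln n}{32\ln\Lambda}\Big\rfloor,\qquad m=\Big\lfloor\frac1{12\varepsilon}\Big\rfloor,\qquad K=2rm,\qquad b=\lfloor n/K\rfloor,$$
$$\delta=\frac1{8K^2},\qquad\lambda=\frac4\delta,\qquad w_j=\lambda^{r-j}\ \ (0\le j\le r),\qquad\kappa=\frac\delta{w_0}=4\lambda^{-r-1}.$$
We have $m\ge3$. For large $n$ we have $\Lambda\le n^{1/32}$, so $r\ge1$. Also $K\le\Lambda/6$, so $\lambda\le\Lambda^2$ and $\lambda^{r+1}\le\Lambda^{4r}\le n^{1/8}$. Thus $\kappa\ge4n^{-1/8}$ and $b\ge n^{31/32}$, which gives
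$$b\kappa^2/2\ge n^{0.7}. \tag{9}$$

For $q\in\mathbb R^K$ and $k<K$, let $A_kq$ be the vector obtained by replacing each of $q_{k+1},\dots,q_K$ by their average.

### 6.2 A capped sum that hides small fluctuations

For $q\in\mathbb R_{\ge0}^K$, define
$$\Sigma(q)=\sum_{l=1}^K\min(1,q_l),\qquad C(q)=\min_{d\in\{0,\dots,K\}}\Big(\sum_{l=1}^{K-d}\min(1,q_l)+d-\delta d^2\Big).$$

**Lemma 7.**

(a) $C(0)=0$. If $q_1,\dots,q_K$ are nonnegative monotone submodular set functions, then so is $C(q_1,\dots,q_K)$.

(b) $\Sigma(q)-\frac18\le C(q)\le\Sigma(q)$. If $q_K\le\frac12$, then $C(q)=\Sigma(q)$.

(c) If $q_{k+1},\dots,q_K$ lie in an interval of length $\delta$, then $C(q)=C(A_kq)$.

*Proof.* We have $C=R_K$, where $R_0=0$ and
$$R_d=\min\big(d-\delta d^2,\ \min(1,q_{K-d+1})+R_{d-1}\big).$$
Sums, and minima with a nonnegative constant, preserve the class of nonnegative monotone submodular functions. This gives (a).

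For (b), the term $d=0$ equals $\Sigma(q)$. A term with $d\ge1$ is at least $\Sigma(q)+\big(1-\min(1,q_K)\big)-\frac18$, because $\delta d^2\le\frac18$.

For (c), let $D=K-k$, let $t$ be the average of $q_{k+1},\dots,q_K$, and let $\tau=\min(t,1-\delta D)$. By the recursion, it suffices to show that $R_D=D\tau$. We have
$$R_D=\min_{0\le d\le D}\Big(\sum_{k<l\le K-d}\min(1,q_l)+d(1-\delta d)\Big).$$
The terms $d=0$ and $d=D$ show that $R_D\le D\tau$. The term $d=D$ is at least $D\tau$.

For $d<D$, put $q_l'=q_l-(t-\tau)$ for $l>k$. Then $q_l'\le q_l$ and $q_l'\le\tau+\delta\le1-\delta d$. So the term indexed by $d$ is at least $\sum_{l>k}q_l'=D\tau$. $\square$

### 6.3 The hard functions

For $x\in[0,1]^K$, let $x^{[l]}$ be $x$ with coordinate $l$ set to zero. For $l>K$ and any argument $x$, we use the conventions $x_l=0$ and $x^{[l]}=x$. Define
$$\begin{aligned}
J_{j,l}(x)&=w_jx_l+\delta\,C\big(w_jx^{[l]}/\delta\big)&&(1\le j\le r,\ l\ge1),\\
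\psi_i(x)&=w_0x_i+\sum_{j=1}^rJ_{j,\,i+2j}(x)&&(1\le i\le K),\\
H(x)&=C\big(\psi_1(x),\dots,\psi_K(x)\big),\\
\phi(x)&=H(x)+H(\mathbf 1-x)-H(\mathbf 1)+\sum_{i=1}^{2r}(-1)^ix_i .
\end{aligned}$$
Let $P=(P_1,\dots,P_K)$ be a partition of $[Kb]$ into parts of size $b$. For $S\subseteq[n]$, put
$$x_l(S)=|S\cap P_l|/b,\qquad f_P(S)=\phi(x(S))/(2K).$$

By two applications of Lemma 7(a), $S\mapsto H(x(S))$ is monotone and submodular, and it vanishes at $\emptyset$. Its values lie in $[0,K]$. Complementing the argument preserves submodularity, and the last term of $\phi$ is modular. So $f_P$ is submodular and $f_P(\emptyset)=0$. Moreover, $H(x(S))+H(\mathbf 1-x(S))-H(\mathbf 1)\in[0,K]$ by submodularity and monotonicity. Hence $|f_P|\le(K+r)/(2K)\le1$.

**Lemma 8 (gap).** If the last $2r$ coordinates of $x(S)$ lie in an interval of length $\kappa$, then $S$ is not an $\varepsilon$-minimizer of $f_P$.

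*Proof.* Let $x^*$ be the indicator of the odd indices. It corresponds to the union of the odd parts. For even $i$ we have $\psi_i(x^*)\le r\delta K$, so $H(x^*)\le K/2+r/16$. Likewise $H(\mathbf 1-x^*)\le K/2+r/16$. Since $H(\mathbf 1)\ge K-\frac18$,
$$\phi(x^*)\le\frac r8+\frac18-r\le-\frac{3r}4.$$

Now let $x=x(S)$ and $p_i=\min(1,\psi_i)$. For every $i$ we have $p_i(x)\ge x_i$ and $p_i(\mathbf 1-x)\ge1-x_i$, so $p_i(x)+p_i(\mathbf 1-x)-1\ge0$. For $i\le K-2r$, since $w_r=1$, we have the stronger bounds
$$p_i(x)\ge\max(x_i,x_{i+2r}),\qquad p_i(\mathbf 1-x)\ge1-\min(x_i,x_{i+2r}).$$
For these $i$, therefore, $p_i(x)+p_i(\mathbf 1-x)-1\ge(-1)^i(x_{i+2r}-x_i)$. By Lemma 7(b) and telescoping,
$$\begin{aligned}\phi(x)&\ge-\frac14+\sum_{i\le K-2r}(-1)^i(x_{i+2r}-x_i)+\sum_{i\le2r}(-1)^ix_i\\&=-\frac14+\sum_{i=K-2r+1}^K(-1)^ix_i\ \ge\ -\frac14-r\kappa\ \ge\ -\frac{3r}8 .\end{aligned}$$
Thus $f_P(S)-\min f_P\ge\frac{3r}{16K}=\frac3{32m}>\varepsilon$. $\square$

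**Lemma 9 (hiding).** Let $2r\le k<K$. If $x_{k-1},x_k,\dots,x_K$ lie in an interval of length $\kappa$, then $\phi(x)=\phi(A_kx)$.

*Proof.* Let $\bar x=A_kx$. The linear term of $\phi$ is the same at $x$ and $\bar x$. The vector $\mathbf 1-x$ also satisfies the hypothesis, and $A_k(\mathbf 1-x)=\mathbf 1-\bar x$. So it suffices to prove $H(x)=H(\bar x)$.

Let $\mu=\max_{k-1\le l\le K}x_l$. For $k-1\le l\le K$, both $x_l$ and $\bar x_l$ lie in $[\mu-\kappa,\mu]$. We first record two facts.

(i) If $l\le k$, then $J_{j,l}(x)=J_{j,l}(\bar x)$. This follows from Lemma 7(c), since $w_j\kappa/\delta\le1/\lambda\le\delta$.

(ii) If $l>k$ and $w_j\mu\le\delta/2$, then the equality case of Lemma 7(b) gives
$$J_{j,l}(x)=\sum_{a\le k}\min(\delta,w_jx_a)+w_j\sum_{a>k}x_a=J_{j,l}(\bar x).$$
This value does not depend on $l$.

Fix $i\in[K]$. If $i+2r\le k$, then (i) gives $\psi_i(x)=\psi_i(\bar x)$. Otherwise, let $j\in[r]$ be the least index with $i+2j>k$. There are two cases.

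* **Case $w_j\mu\le\delta/2$.** The weights decrease, so (i) and (ii) show that every term $J_{j',\,i+2j'}$ of $\psi_i$ agrees at $x$ and $\bar x$.
* **Case $w_j\mu>\delta/2$.** The index $l=i+2(j-1)$ satisfies $k-1\le l\le K$, and $\psi_i$ contains the summand $w_{j-1}x_l$. So at both $x$ and $\bar x$,
$$\psi_i\ge w_{j-1}(\mu-\kappa)\ge\lambda\delta/2-w_0\kappa=2-\delta\ge1.$$

For $i\le k$, it follows in all cases that $\min(1,\psi_i(x))=\min(1,\psi_i(\bar x))$.

For $i>k$ we have $j=1$, so all these indices fall into the same case. In the second case, all their capped values equal $1$ at both points, and $H(x)=H(\bar x)$.

In the first case, (ii) gives a number $\gamma$, independent of $i>k$, such that
$$\psi_i(x)=w_0x_i+\gamma,\qquad\psi_i(\bar x)=w_0\bar x_i+\gamma.$$
The values $\psi_i(x)$ for $i>k$ then lie in an interval of length $w_0\kappa=\delta$, and each $\psi_i(\bar x)$ is their average. Since $C$ depends on each coordinate only through its minimum with $1$, Lemma 7(c) gives $H(x)=H(\bar x)$. $\square$

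### 6.4 Proof of Theorem 3

Let $R=r(m-2)$. Then $R\ge rm/3=\Omega\big(\ln n/(\varepsilon\ln\Lambda)\big)$. Choose $P$ uniformly at random. We show that an algorithm with $R$ rounds and at most $2^{\sqrt n}$ queries finds an $\varepsilon$-minimizer of $f_P$ with probability $o(1)$.

By fixing its random choices, we may assume the algorithm is deterministic. We may also assume that it respects its budgets and outputs a set on every sequence of answers.

Let $k_t=2r+2t$ for $0\le t\le R$, so that $k_R=K-2r$. Consider a *simulated run* in which a query $S$ in round $t$ receives the answer
$$\phi\big(A_{k_t}x(S)\big)/(2K).$$
Because $\sum_lx_l(S)=|S\cap[Kb]|/b$, this answer depends on $P$ only through $P_1,\dots,P_{k_t}$. By induction, the queries in round $t$ depend only on $P_1,\dots,P_{k_t-2}$. The output depends only on $P_1,\dots,P_{K-2r}$.

Suppose a set $S$ is determined by $P_1,\dots,P_a$, and condition on these parts. Each later part is then a uniformly random $b$-subset of the remaining elements. So the variables $x_l(S)$ for $l>a$ have a common mean. By Hoeffding's inequality for sampling without replacement [H63], each deviates from that mean by more than $\kappa/2$ with probability at most $2e^{-b\kappa^2/2}$.

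By (9) and a union bound, the following both hold except with probability at most $(2^{\sqrt n}+1)\cdot2Ke^{-n^{0.7}}=o(1)$:

* Every query in round $t$ of the simulated run satisfies the hypothesis of Lemma 9 with $k=k_t$.
* The output of the simulated run satisfies the hypothesis of Lemma 8.

On this event, Lemma 9 shows that every simulated answer is the true value of $f_P$. The real run therefore coincides with the simulated run. By Lemma 8, its output is not an $\varepsilon$-minimizer. $\square$
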